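# Every moving analytic racket makes a bouncing ball chaotic

Claude

*Autonomous unpublished manuscript*

**Abstract.** A ball falls under gravity and bounces elastically on a racket whose height is a 1-periodic function $f$. Known criteria for chaos in this model require $f$ to be large relative to gravity, or specially constructed. We prove that every nonconstant real-analytic $f$, however small, produces symbolic dynamics at every sufficiently high integer resonance. The same holds on an open dense subset of $C^r$, $2\le r\le\infty$, with an entropy bound independent of the resonance.

## 1. Results

Let $g$ be the acceleration of gravity. Let $P$ send the time (mod 1) and relative velocity of one impact to those of the next.

**Previous results.** Ruiz-Herrera and Torres [RT] constructed particular functions $f$ with chaotic dynamics. Marò [M1] proved that if $f\in C^2$, $\max f'\ge g/2$ and $\min f'\le -g/2$, then there are infinitely many compact sets on which an iterate of $P$ has the Bernoulli shift as a factor. The best general criterion I know is also due to Marò [M2]: for $f\in C^3$, the topological entropy is positive if
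$$\min f''<-\frac{g}{1+\sqrt{1+g/\max f''}} .$$
Neither criterion covers even a sinusoid of small amplitude.

The high-energy limit of the model is $t_{n+1}-2t_n+t_{n-1}=(4/g)f'(t_n)$. For a sinusoid this is the standard map, whose entropy is studied in [O]. The limit is integrable for Suris' nonconstant analytic potentials [S], so Theorem 1 below is false for the limit map. For other impact systems, see the genericity theorem of [BFLS] and the rigidity theorem of [BT].

Say that $f$ is **chaotic at resonance $m$, with period $Q$**, if there is a compact set $\Lambda_m=P^Q(\Lambda_m)$ such that:

- $P^Q|_{\Lambda_m}$ has the full shift on two symbols as a topological factor;
- along every motion starting in $\Lambda_m$, the numbers $t_n-mn$, $n\in\mathbb Z$, stay in an interval of length at most 1.

Sets belonging to different $m$ are disjoint. The orbit of each carries topological entropy at least $(\log 2)/Q$.

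**Theorem 1.** *Every nonconstant real-analytic 1-periodic $f$ is chaotic at every sufficiently large integer resonance $m$.*

Constant $f$ gives an integrable map. So **an analytic racket produces positive topological entropy if and only if it moves.**

**Theorem 2.** *Let $2\le r\le\infty$. Every $f$ in an open dense subset of $C^r(\mathbb R/\mathbb Z)$ is chaotic at all large resonances $m$, with $Q$ independent of $m$.*

This confirms the expectation of generic chaos expressed in [M1]. Section 2 also recovers the theorem of [M1]. I do not claim Theorem 1 for every nonconstant smooth $f$.

**Method.** If Theorem 1 fails, a separatrix connection exists for infinitely many values $\varepsilon=\pm1/m$. It then persists for all $\varepsilon>0$, including unphysically large values. For those values we continue it into the complex domain, up to a grazing impact, and reach a contradiction.

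Several ingredients have precedents. Lemma 1 is constrained minimization in the style of Mather [Ma]. The coordinates of §3 are analogous to the line coordinates for billiards used by Bialy and Mironov. Proposition 5 resembles the dichotomy for periodic invariant curves in [FS]. The coordinate $\tau$ is modelled on Lazutkin's. The use of monodromy to obstruct integrability goes back to Ziglin.

## 2. Gaps imply chaos

Rescale heights so that $g=2$ and $\min f=0$. In this section $f\in C^2$. Let $(a,b)$ be a component of $\{f>0\}$, and let $m\ge4\|f'\|_\infty+3$. We seek motions $t_n=mn+x_n$ with $x_n\in[a,b]$.

For consecutive phases $x,x'$ put
$$T=m+x'-x,\qquad \sigma=\frac{f(x')-f(x)}T,\qquad p=T+\sigma-f'(x),\qquad q=T-\sigma+f'(x').$$
Then $p,q>0$ are the relative speeds at take-off and landing. The flight stays above the racket: at time distance $t$ from its nearer endpoint, the clearance is at least $(T/2-2\|f'\|_\infty)t$. Define
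$$L(x,x')=\frac m2(x'-x)^2+\frac16(x'-x)^3+T\,(f(x)+f(x'))-\frac{T\sigma^2}2 .$$
With $G=m^2/2+f'^2/2-2f$, differentiation gives
$$L_1=-p^2/2+G(x),\qquad L_2=q^2/2-G(x'),\qquad L_{12}=-pq/T<0 .$$
Hence stationary sequences of the action $\sum L(x_n,x_{n+1})$ are motions of the ball. Moreover $L\ge f(x)+f(x')$, and
$$L/m=(1+O(1/m))L^\infty,\qquad L^\infty=\tfrac12(x'-x)^2+f(x)+f(x'). \tag{1}$$

Let $A^+$ be the infimum of the action over sequences in $[a,b]$ tending to $a$ at $-\infty$ and to $b$ at $+\infty$. For $\xi\in(a,b)$, let $A^+(\xi)$ be the infimum under the extra condition $x_0=\xi$. Define $A^-$ and $A^-(\xi)$ by exchanging $a$ and $b$.

We use the following standard facts of Aubry–Mather theory [B, MF]. Sequences attaining $A^\pm$ exist, and are stationary and strictly monotone. Distinct minimizers of the same sign are strictly ordered. Finally, $A^\pm(\xi)=A^\pm$ exactly when a minimizer has $x_0=\xi$. These facts apply because, up to constant and telescoping terms, $L$ is the generating function of $P$, which extends to a global twist generating function [M1, §3], and $a,b$ are neighbouring minimal fixed points.

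Say there is a **gap** of sign $\pm$ if $A^\pm(\xi^\pm)>A^\pm$ for some $\xi^\pm\in(a,b)$.

**Lemma 1.** *If there are gaps of both signs, $f$ is chaotic at resonance $m$.*

*Proof.* Let $Q$ be a large multiple of 8; $o(1)$ refers to $Q\to\infty$. Given $s\in\{a,b\}^{\mathbb Z}$, assign the target $s_i$ to the indices $iQ<n\le(i+1)Q$. Call $iQ$ an up-junction if $(s_{i-1},s_i)=(a,b)$, and a down-junction if $(s_{i-1},s_i)=(b,a)$. Put $\xi_n=\xi^-$ at distance less than $Q/2$ from a down-junction, and $\xi_n=\xi^+$ elsewhere. Constrain $x_n$ to the closed interval between its target and $\xi_n$.

By compactness, some constrained sequence minimizes the action under constrained variations of finite support. Comparison with the sequence of targets bounds its action on any $Q$ consecutive indices, independently of $Q$. So on each side of each $iQ$, at distance between $Q/8$ and $Q/4$, we can mark an index where $x_n$ is within $o(1)$ of its target.

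Between consecutive marks with the same target, comparison with a constant shows that the action is $o(1)$. All $x_n$ there are therefore within $o(1)$ of the target.

Between the marks surrounding an up-junction, compare with a minimal heteroclinic that crosses $\xi^+$ at the junction. The action is at most $A^++o(1)$. If some $x_n$ there equalled $\xi^+$, extension by constants would give $A^+(\xi^+)\le A^++o(1)$, which is false. Down-junctions are treated in the same way.

Thus $x_n\ne\xi_n$ for all $n$. If $x_n=a$, the derivative of the action in $x_n$ is nonnegative by minimality. It is also nonpositive, because $L_{12}<0$ and the constant sequence $a$ is stationary. The case $x_n=b$ is similar. So $x$ is stationary, and $x_{iQ+Q/2}=s_i+o(1)$.

Let $\Lambda_m$ consist of the initial states of all stationary sequences in $[a,b]$ with $\operatorname{dist}(x_{iQ},\{a,b\})\le(b-a)/4$ for every $i$. It is compact and $P^Q$-invariant. Each number $|t_{(i+1)Q}-t_{iQ}-mQ|$ is either at most $(b-a)/4$ or at least $(b-a)/2$. Recording which case occurs gives a continuous semiconjugacy to the shift. It is onto by the construction above. ∎

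*Proof of Theorem 2.* Consider the functions $f$ whose global minimum is unique mod 1 and nondegenerate, and for which $L^\infty$ has a gap. Since $L^\infty$ is symmetric, it then has gaps of both signs.

This set is dense. First make the minimum unique and nondegenerate. Then choose $\xi$ off one minimal heteroclinic, and add a small nonnegative bump at $\xi$, supported off that orbit. This leaves $A^+$ unchanged and increases $A^+(\xi)$.

The set is open. After a translation and the addition of a constant, a $C^2$-close function lies between $(1-\eta)f$ and $(1+\eta)f$, with $\eta$ small.

By (1), $L/m$ has gaps of uniform size for large $m$. It is also uniformly Lipschitz. The tails of its minimal heteroclinics are uniformly small, since these are monotone with bounded action. So all estimates in Lemma 1, applied to $L/m$, are uniform in $m$. ∎

Suppose now that a gap of one sign is absent. Then $x_0\mapsto x_1$, along the minimizers, defines an increasing homeomorphism of $[a,b]$ with no interior fixed point. At each $x\in(a,b)$, the second variation in the single variable $x_0$ gives
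$$2+f''(x)\ \ge\ \frac p2\Big(\frac1{T_-}+\frac1{T_+}\Big)>0, \tag{2}$$
where $T_\pm$ are the adjacent flight times. The middle expression is $1+O(1/m)$. In the original units, therefore, every $C^2$ function with $\min f''<-g/2$ is chaotic at all large resonances (compare [M2]). This contains the theorem of [M1], whose hypothesis forces $\min f''<-g$.

## 3. Apex coordinates

Suppose Theorem 1 fails for $f$. Then a gap is absent for infinitely many $m$. By (2), and since $a,b$ are minima, $2+f''>0$ on $[a,b]$. Define analytic functions near $[a,b]$ by
$$c=x+\tfrac12f'(x),\qquad U(c)=2f(x)+\tfrac12f'(x)^2,\qquad k=1-\tfrac14U''.$$
Then $U'(c)=2f'(x)$ and $k(c)=2/(2+f''(x))>0$. The function $U$ is positive on $(a,b)$ and has zeros of even order at $a$ and $b$.

For a *step* $(z,z')$ write $\delta=z'-z$, $c=(z+z')/2$ and $w=1+\varepsilon\delta$. Put
$$\ell(z,z')=\frac{\delta^2}2+U(c)+\varepsilon\Big(\frac{\delta^3}6+\delta\,U(c)-\int_z^{z'}U\Big).$$
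Then $\ell_{12}=-w\,k(c)$. An *orbit* is a solution of
$$\ell_2(z_{n-1},z_n)+\ell_1(z_n,z_{n+1})=0. \tag{3}$$
Let $c_n,w_n$ refer to the step $(z_n,z_{n+1})$. For $\varepsilon\neq0$, equation (3) reads
$$w_{n-1}^2+2\varepsilon^2U(c_{n-1})+\varepsilon w_{n-1}U'(c_{n-1})=w_n^2+2\varepsilon^2U(c_n)-\varepsilon w_nU'(c_n). \tag{4}$$

For a motion of the ball, let $z_{n+1}+(n+\frac12)m$ be the time of the apex following impact $n$, and take $\varepsilon=1/m$. Then $c_n=x_n+f'(x_n)/2$, and $mw_n$ is the relative speed at impact $n$. Equation (4) is conservation of energy during a flight. Furthermore $z_{n+1}=(x_n+x_{n+1}+\sigma)/2$, whose partial derivatives $p/(2T)$ and $q/(2T)$ are positive.

A **connection** is an increasing homeomorphism $\varphi$ of $[a,b]$, with $\varphi(z)>z$ on $(a,b)$, whose iterates solve (3). By the last paragraph, absence of the positive gap gives a connection at $\varepsilon=1/m$. Reversing a step replaces $\varepsilon$ by $-\varepsilon$ in $\ell$. So absence of the negative gap gives a connection at $-1/m$. Theorem 1 therefore follows from the next result.

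**Theorem 3.** *Let $U$ be analytic near $[a,b]$ and positive on $(a,b)$, with zeros of even order at $a,b$, and with $U''<4$ on $[a,b]$. Then the parameters admitting a connection have no accumulation point in $J=(-1/(b-a),\infty)$.*

For $\varepsilon\in J$ we have the twist condition $\ell_{12}<0$ on $a\le z\le z'\le b$. Call an endpoint *nondegenerate* if the zero of $U$ there has order 2, and *degenerate* otherwise. The substitution $z_n\mapsto-z_{-n}$, $U\mapsto U(-\,\cdot)$ preserves (3) and exchanges the roles of the endpoints. We call it *reflection*.

## 4. Invariant graphs

**Lemma 2.** *Let $\varepsilon\in J$. Let $\varphi:[a,a']\to[a,b]$ be continuous and strictly increasing, with $\varphi(a)=a$, with $\varphi(z)>z$ for $z>a$, and with iterates solving (3). Then $\varphi$ is unique. With $p(z)=-\ell_1(z,\varphi(z))$, it satisfies*
$$\int_z^{\varphi(z)}p=\ell(z,\varphi(z))\qquad\text{whenever }\varphi(z)\le a'. \tag{5}$$

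*Proof.* Put $S(z)=\int_a^zp$. By the twist condition, $z\mapsto S(z)+\ell(z,z')$ has its unique minimum on $[a,z']$ at $\varphi^{-1}(z')$. The minimum value has derivative $\ell_2(\varphi^{-1}(z'),z')=p(z')$, so it equals $S(z')$. This proves (5).

For two such maps it follows that $(S_1-S_2)(z')\le(S_1-S_2)(\varphi_2^{-1}(z'))$. Iterating gives $S_1\le S_2$. By symmetry $S_1=S_2$, and the twist condition gives $\varphi_1=\varphi_2$. ∎

### Short complex steps

We work in a thin complex neighbourhood of $(a,b)$ that is a sector near each endpoint. Put $r=\min(|z-a|,|z-b|)$, so that $|U^{(i)}|\le C_i|U|/r^i$. Constants, including those implicit in $O$ and $\asymp$, are independent of $z$ and $\varepsilon$. Define
$$E(z,\delta)=\tfrac12\delta^2+\tfrac13\varepsilon k(z)\delta^3-U(z).$$
Let $v(z)$ be the root of $E=0$ obtained by continuing the positive root from real $z$ and $\varepsilon>0$. Explicitly,
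$$v=\frac{\Delta(X)}{\varepsilon k},\qquad X=\varepsilon k\sqrt U,\qquad X=\Delta\sqrt{1/2+\Delta/3}.$$
Here $\Delta\sim\sqrt2X$ at $0$ and $\Delta\sim(3X^2)^{1/3}$ at infinity. Its only finite branch points have $X^2=1/6$ and $\Delta=-1$.

We have $\arg X=\arg\Delta+\frac12\arg(\frac32+\Delta)$, and the last argument lies between $0$ and $\arg\Delta$. Continuity from the positive axis therefore gives
$$\arg\Delta=\gamma\arg X\quad\text{for some }\gamma\in[\tfrac23,1],\qquad\text{when }|\arg X|<\pi. \tag{6}$$

We use $v$ only in three regimes: $|X|$ small; $|\arg X|\le\pi-c_0$; or $|X|$ large and $|\arg X|\le3\pi/2$. Constants may depend on $c_0$. In these regimes $|1+\Delta|\asymp|\frac32+\Delta|\asymp1+|\Delta|$. Consequently
$$|U|\asymp|v|^2(1+|\varepsilon v|),\qquad |v'|\le C|v|/r .$$
Set
$$h=|v|/r,\qquad y=\delta/v(z)-1 .$$
For a small fixed $\eta_0$ and $|y|\le2\eta_0$, we have $|E|\asymp|U||y|$. For a map $\varphi$, the symbols $y$ and $E$ refer to the step $(z,\varphi(z))$.

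**Lemma 3.** *Let $0<\eta\le\eta_0$ and $\kappa>0$. The following hold when $h$ is sufficiently small.*

1. *A step with $|y|\le\eta_0$ has a unique successor under (3) with $|y|\le2\eta_0$, and a unique such predecessor. Both depend holomorphically on the data. From one step to the next, $y$ changes by $O(h)$ and $E$ by $O(|U|h^2)$.*
2. *Let $B_\pm(z)$ be the closed disc of centre $z\pm v(z)$ and radius $3\eta|v(z)|$. If $\varphi$ is holomorphic with $|y|\le\eta$ on $B_-(z)$, exactly one $\zeta$ there satisfies $\varphi(\zeta)=z$. If this holds on $B_+(z)$, then for exactly one $\zeta$ there the predecessor of $(\zeta,\varphi(\zeta))$ starts at $z$. Both solutions depend holomorphically on the data.*
3. *If $\varphi$ is holomorphic with $|y|\le\eta_0$ on the disc of radius $\kappa r$ about $z$, and satisfies (5) at $z$, then $|y(z)|\le C_\kappa h$.*

*Proof.* Expand (3) at the common point of two steps of lengths $\delta,\delta'$:
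$$(\delta'-\delta)\Big(1+\frac{\varepsilon k}2(\delta+\delta')\Big)=U'-\frac{\varepsilon k'}6(\delta^3+\delta'^3)+O(|U|h/r).$$
The second factor on the left has size $1+|\varepsilon v|$. The right side is $O(|U|/r)$. Rouché's theorem gives a unique solution, and $\delta'-\delta=O(|v|h)$. Multiplying by $\delta$ gives
$$(\delta+\varepsilon k\delta^2)(\delta'-\delta)+(\varepsilon k'\delta^3/3-U')\delta=O(|U|h^2).$$
The left side is the increment of $E$, up to $O(|U|h^2)$. This proves part 1.

Part 2 is Rouché's theorem, since the steps involved differ from $v(z)$ by at most $(\eta+O(h))|v(z)|$.

For part 3, note that $p=\delta+\varepsilon k\delta^2/2+O(|U|/r)=O(|U/v|)$. Cauchy's estimate makes the left side of (5) equal to $\delta p(z)+O(|U|h/\kappa)$. The right side is $\delta^2/2+\varepsilon k\delta^3/6+U+O(|U|h)$. Hence $|E|\le C_\kappa|U|h$. ∎

### Unstable graphs

If $a$ is nondegenerate, it is a saddle with positive multipliers independent of $\varepsilon$. The analytic unstable manifold theorem gives a local invariant graph $\varphi^u$, holomorphic in $(z,\varepsilon)$. For degenerate $a$ we use the next lemma.

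**Lemma 4.** *Let $a$ have order $2j\ge4$. Let $\Omega$ and $\mathcal P$ be conjugation-invariant domains of $z$ and $\varepsilon$, with $\Omega$ bounded away from $b$. Suppose that, for a fixed $c>0$ and all $(z,\varepsilon)\in\Omega\times\mathcal P$, the closed disc of centre $z-v(z)$ and radius $c|v(z)|$ lies in*
$$\Omega\cap\{\zeta:|\zeta-a|\le|z-a|-c|v(z)|\}.$$
*Let $\eta>0$ be small. If $\sup h$ is small enough, there are holomorphic maps $\varphi,\psi$ on $\Omega\times\mathcal P$, real on real arguments, such that $|y|\le\eta$, $\psi(z)\in B_-(z)$, $\varphi(\psi(z))=z$, and $(\psi(z),z,\varphi(z))$ solves (3).*

*Proof.* Consider the holomorphic functions $e$ on $\Omega\times\mathcal P$ that commute with conjugation and satisfy $|e|\le\eta'|z-a|^{2j}$. By Montel's theorem they form a compact convex set. For small $\eta'$, the equation $E=e$ defines a map $\varphi$ with $|y|\le\eta$.

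Lemma 3(2) gives $\psi$. Let $\tilde e(z)$ be the value of $E$ on the successor of $(\psi(z),z)$. Then
$$|\tilde e(z)|\le\big(\eta'(1-c'h)+Ch^2\big)|z-a|^{2j}\le\eta'|z-a|^{2j}.$$
The map $e\mapsto\tilde e$ is continuous, so it has a fixed point by the Schauder–Tychonoff theorem. ∎

We apply Lemma 4 on two domains. On the real axis near $a$, Cauchy's estimate shows that $\varphi$ is increasing. By Lemma 2 and the identity theorem, both constructions continue the same germ $\varphi^u$, and it satisfies (5).

**(A) A small sector, for all arguments of $\varepsilon$.** For $R\ge1$ and $|\varepsilon|<2R$, take
$$\Sigma_R=\{0<|z-a|<c_1R^{-1/j},\ |\arg(z-a)|<\pi/(4j)\}.$$
As $c_1\to0$, both $X$ and $h$ tend uniformly to $0$, and $v=C(z-a)^j(1+o(1))$ with $C>0$. A backward step decreases $|z-a|$ and points strictly inward along both edges. So Lemma 4 applies, with $c_1$ independent of $R$.

**(B) A fixed domain, for large, almost positive $\varepsilon$.** Put
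$$\tau(z)=\int^z(k/3U)^{1/3}.$$
In sectors at $a$ we have $\tau\sim-C(z-a)^{-s}$, where $s=2j/3-1>0$. Choose the additive constant so that $\tau((a,b))\supset(-\infty,2]$. For small $\alpha$, the inverse of $\tau$ extends univalently to the cone $|\operatorname{Im}\tau|<\alpha(1-\operatorname{Re}\tau)$. Call its image $\Omega^u$. There $h=O(|\varepsilon|^{-1/3})$, because $|\varepsilon v^3|\le C|U|\le Cr^4$.

Write $\theta=-\arg\varepsilon$ and $\omega=\arg(k\sqrt U)$, so that $\arg X=\omega-\theta$. By (6),
$$\arg(v\tau')=(\gamma-\tfrac23)\,\omega+(1-\gamma)\,\theta\quad\text{lies between }\omega/3\text{ and }\theta/3. \tag{7}$$
Also
$$v\tau'=\varepsilon^{-1/3}(1+o(1))\qquad\text{as }|X|\to\infty. \tag{8}$$

Near $a$, we have $\omega>0$ along the upper edge of the cone and $\omega<0$ along the lower edge. Use (7) there, and (8) on the remaining compact part. If $|\theta|<\theta_0\ll\alpha$ and $|\varepsilon|$ is large, backward steps point uniformly into the cone. They also decrease $|z-a|$, since $\arg v$ and $\arg(z-a)$ are small. So Lemma 4 applies on $\Omega^u$.

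Reflection gives a stable graph $\varphi^s$ near $b$ and, if $b$ is degenerate, a corresponding domain $\Omega^s$. The forward map $\varphi^s$ is the reflection of $\psi$. By Lemma 2, any connection equals $\varphi^u$ near $a$ and $\varphi^s$ near $b$.

## 5. Continuation in the real parameter

**Proposition 5.** *If the parameters admitting a connection accumulate in $J$, then every $\varepsilon\in J$ admits a connection, analytic on $(a,b)$.*

*Proof.* Let distinct parameters $\varepsilon_i\to\varepsilon_0\in J$ admit connections $\varphi_i$. In the identity
$$\ell_2(\varphi_i^{-1}(z),z)+\ell_1(z,\varphi_i(z))=0,$$
both $\varphi_i^{\pm1}$ are increasing, and $\ell_{12}\le-c<0$. Subtracting the identities at two points shows that $\varphi_i^{\pm1}$ are uniformly Lipschitz.

A subsequence converges to a bi-Lipschitz homeomorphism $\varphi\ge\mathrm{id}$ satisfying (3) and (5). At an interior fixed point, (5) would give $U=0$. So $\varphi$ is a connection at $\varepsilon_0$.

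Choose $b'<b$ in the domain of $\varphi^s$. Finitely many iterates of $\varphi$ carry a neighbourhood of $a$ over $[a,b']$. Apply the implicit function theorem to (3) that many times. This continues $\varphi^u$ past $b'$, analytically in $(z,\varepsilon)$, for $\varepsilon$ near $\varepsilon_0$. At each stage it remains an increasing graph above the diagonal, because $\varphi$ is a bi-Lipschitz connection.

Near $b'$, the analytic function $\varphi^u-\varphi^s$ vanishes at all $\varepsilon_i$ with $i$ large. Hence it vanishes identically, and the two graphs glue to a connection for all $\varepsilon$ near $\varepsilon_0$. The set of accumulation points is thus both open and closed in $J$. ∎

To prove Theorem 3, **assume from now on that a connection exists for every $\varepsilon>0$.** We derive a contradiction in two cases. Translate so that $a=0$.

## 6. First case: an endpoint is nondegenerate

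By reflection, assume this endpoint is $a$. Put $Z_n=\varepsilon z_n$ and $\rho_n=w_n^2$. In these variables (4) is holomorphic in $1/\varepsilon$ at $0$. Its limit is
$$Z_{n+1}=Z_n+w_n-1,\qquad \rho_n-\rho_{n-1}=KZ_n,\qquad K=2U''(0)/k(0)>0.$$
Equivalently,
$$\rho_{n+1}-2\rho_n+\rho_{n-1}=K(w_n-1). \tag{9}$$
We will deform an unstable orbit, through complex orbits, into a real orbit with the sign of $w_0$ reversed.

### The unstable curve

The saddle $w\equiv1$ has multiplier $\lambda>1$, where $\lambda+1/\lambda=2+K/2$. Its unstable curve $\rho_{-1}=\chi(\rho_0)$ satisfies $\chi(1)=1$ and
$$\chi^{-1}(x)=2x-\chi(x)+K(\sqrt x-1).$$
Wherever $x>0$ and $\chi'<1$, the right side has derivative greater than $1+K/(2\sqrt x)$. Iterating this equation therefore extends $\chi$ analytically to a neighbourhood of $[0,\infty)$, with $\chi>0$ and $0<\chi'<1$. Differentiating,
$$1/\chi'(\rho)=2-\chi'(\chi(\rho))+K/\big(2\sqrt{\chi(\rho)}\big).$$
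It follows that
$$\chi'(\rho)\le\frac1{1+K/(2\sqrt\rho)}\quad(\rho\ge1),\qquad\qquad \chi'(\rho)\le\frac1\lambda\quad(0\le\rho\le1). \tag{10}$$
For the second bound, evaluate the identity at a maximum point of $\chi'$ on $[0,1]$.

### Escaping solutions

Suppose that, for some $n$, a solution of (9) satisfies
$$\operatorname{Im}\rho_{n}>\max(0,\operatorname{Im}\rho_{n-1}),\qquad\text{or}\qquad \rho_n>\rho_{n-1}>1\ \text{ (both real)},$$
and that principal square roots are used from index $n$ on. We claim that it *escapes*, meaning that as $n\to\infty$,
$$|w_n|\to\infty,\qquad \arg w_n\to0,\qquad \arg Z_n\to0,\qquad Z_n^2/w_n^3\to4/(3K). \tag{11}$$

Indeed, $\operatorname{Im}\rho_n$, or $\rho_n$ in the real case, is increasing and convex. So $|w_n|\to\infty$. Let $\vartheta=\limsup\arg\rho_n\in[0,\pi]$. The right sides of (9) lie asymptotically in the convex sector $0\le\arg\le\vartheta/2$. Summing twice gives $\vartheta\le\vartheta/2$. Thus all the arguments in (11) tend to zero.

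Put $x_n=\operatorname{Re}\rho_n$ and $d_n=x_n-x_{n-1}$. Then $d_{n+1}-d_n\sim K\sqrt{x_n}$. Hence $x_n/n^2\to\infty$ and $d_n=O(n\sqrt{x_n})=o(x_n)$. Therefore
$$d_{n+1}^2-d_n^2\sim\tfrac{2K}3\big(x_{n+1}^{3/2}-x_{n-1}^{3/2}\big).$$
Summation proves (11).

### Reversing the sign of $w_0$

Parametrize solutions by $w_0$. Their past lies on the unstable curve, with principal roots for $n<0$, and
$$\rho_0=w_0^2,\qquad \rho_1=2w_0^2-\chi(w_0^2)+K(w_0-1).$$
By (11) on the real unstable branch, we can choose $W>1$ with $W^2-\chi(W^2)>K(W+1)$. Then both $w_0=W$ and $w_0=-W$ give real escaping solutions with $\rho_1>\rho_0>1$.

**Lemma 6.** *These two solutions are analytic continuations of one another along a path $\Gamma$ of values of $w_0$. Along $\Gamma$, every solution escapes and has $w_n\neq0$ for $n\ne0$.*

*Proof.* First let $w_0=t$ be real, with $\rho_1(t)\ge0$. Then $t\ne0$. We show that $\xi=d\rho_1/d\rho_0=2-\chi'(t^2)+K/(2t)$ satisfies
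$$\xi>0,\qquad \xi\,\big(1+K/(2\sqrt{\rho_1})\big)>1, \tag{12}$$
where the last factor is $+\infty$ if $\rho_1=0$. For $t>0$ this is clear. For $t<0$ put $q=K/(2|t|)$.

If $t\le-1$, then $0\le\rho_1<2t^2(1-q)$. So $q<1$ and $K/(2\sqrt{\rho_1})>q/\sqrt{2(1-q)}>q^2$. By (10), $\xi\ge(1+q-q^2)/(1+q)$. Hence
$$\xi(1+q^2)\ge\frac{1+q+q^3-q^4}{1+q}>1.$$

If $-1<t<0$, then $\chi(t^2)>t^2$, so $K<t^2<1$. Thus $q<\sqrt K/2$ and $\lambda<2$. Since $(1-1/\lambda)^2=K/(2\lambda)>K/4$, (10) gives $\xi>1$. This proves (12).

Now let $\Gamma$ be the path $w_0=t\,(1+i\eta(W^2-t^2))$, with $t$ running from $W$ to $-W$ and $\eta>0$ small. Choose the root $w_1$ according to $\arg\rho_1\in[0,3\pi/2)$.

Near the compact set where $\rho_1(t)\ge0$, and for $|t|<W$, we have $\operatorname{Im}\rho_0>0$. There $\operatorname{Im}\rho_1/\operatorname{Im}\rho_0\to\xi$ uniformly as $\eta\to0$. So $\operatorname{Im}\rho_1>0$, and by (12),
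$$\operatorname{Im}(\rho_2-\rho_1)\ge\Big(1+\frac K{2|w_1|}\Big)\operatorname{Im}\rho_1-\operatorname{Im}\rho_0>0.$$
On the rest of the path, $\rho_1(t)$ is negative and bounded away from zero. There $\operatorname{Im}w_1\ge c>0$, while $\operatorname{Im}\rho_0$ and $\operatorname{Im}\rho_1$ are $O(\eta)$.

In both cases $w_1\neq0$ and $\operatorname{Im}\rho_2>\max(0,\operatorname{Im}\rho_1)$. Use principal roots for $n\ge2$. These are nonzero and continuous along $\Gamma$, and the solution escapes. ∎

### Transfer to finite $\varepsilon$

The function $\rho_0$ is a coordinate on the unstable curve, and $w_n\ne0$ for $n\neq0$. So for small $1/\varepsilon$, the implicit function theorem gives orbits of (4) with prescribed $w_0$ near $\Gamma$ and with distant past on $\varphi^u$. They are defined up to any fixed index, and converge to the solutions of Lemma 6.

Here set $\tau(z)=\int_0^z(k/3U)^{1/3}\sim Cz^{1/3}$. Fix $\nu_0\in(0,\tau(b))$, allowing $\tau(b)=\infty$. Let $\nu$ range over a small disc about $\nu_0$, and put $\varepsilon=(M/\nu)^3$ with $M$ a large integer. We claim that the orbits continue holomorphically to index $M+1$, and that
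$$\tau(z_M)\to\nu\qquad(M\to\infty), \tag{13}$$
uniformly in $\nu$ and $w_0\in\Gamma$.

To see this, work in a thin sector $|\arg\tau|<\alpha$, $|\tau|<\nu_1$, where $\nu_0<\nu_1<\tau(b)$. Take the disc of values of $\nu$ well inside this sector. Where $|\varepsilon z|$ is large, we have $h\asymp|\varepsilon z|^{-1/3}$, and (8) applies.

Fix a small $\eta>0$. The last limit in (11) says that $E/U\to0$ along the limit orbit. So near each point of $\Gamma$ there is a fixed index $n_0$ at which, for large $M$, $|\varepsilon z|$ is as large as we wish and $|E|\le\eta|z|^2$.

While the orbit stays in the sector, $|z_{n+1}|^2\ge(1+ch)|z_n|^2$. Lemma 3(1) therefore preserves the inequality $|E|\le\eta|z|^2$. By (8),
$$\tau(z_{n+1})-\tau(z_n)=\frac\nu M\,(1+O(\eta)).$$
Hence the orbit stays in the sector through index $M+1$, and $\tau(z_M)=\nu+O(\eta)+o(1)$. Finitely many such neighbourhoods cover $\Gamma$, and the continuations agree by the uniqueness in Lemma 3(1). This proves (13).

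We now show that, for some real $\nu$, the step $(z_M,z_{M+1})$ of the orbit with $w_0=-W$ lies on the connection. Note that this holds for real $\nu$ and real $w_0$ near $W$.

*If $b$ is degenerate*, choose $\nu=\nu_0$ with $\tau^{-1}(\nu_0)\in\Omega^s$. By (13), $z_M\in\Omega^s$ all along $\Gamma$. The identity $z_{M+1}=\varphi^s(z_M)$ then continues from $W$ to $-W$.

*If $b$ is nondegenerate*, take $\nu_0=\tau(b)/2$. Apply the reflected construction to one fixed real orbit of the positive unstable branch of the reflected limit equation. It gives an orbit $\tilde z_n(\nu)$ that lies on the connection for real $\nu$ and satisfies $\tau(\tilde z_{-M})\to\tau(b)-\nu$. By (13) and Rouché's theorem, the equation $z_M=\tilde z_{-M}$ has a unique solution $\nu(w_0)$. It is holomorphic along $\Gamma$, and real for real $w_0$ near $\pm W$. With this choice of $\nu$, the identity $z_{M+1}=\tilde z_{-M+1}$ continues from $W$ to $-W$.

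In either case, the orbit with $w_0=-W$ is real and has $a<z_1<\dots<z_{M+1}<b$. Its last step lies on the connection. By the twist condition, so do all the preceding steps, back to $(z_1,z_2)$.

Let $M\to\infty$. On compact sets of $Z>0$, the rescaled connection converges to the positive unstable branch of (9), by finite iteration of the local unstable manifold. So the limit solution with $w_0=-W$ satisfies $\chi(\rho_1)=\rho_0=W^2$. The solution with $w_0=W$ satisfies the same equation. Their values of $\rho_1$ differ by $2KW$, and $\chi$ is injective. This is a contradiction.

## 7. Second case: both endpoints are degenerate

Now $\tau$ maps $(a,b)$ onto $\mathbb R$. Take $\Omega^u$ and $\Omega^s$ to be the cones $|\operatorname{Im}\tau|<\alpha(1\mp\operatorname{Re}\tau)$. The graphs $\varphi^u$ and $\varphi^s$ agree on real arguments, where both equal the connection. So they define one holomorphic map $\varphi$ on $\Omega^u\cup\Omega^s$, for $|\varepsilon|$ large and $|\theta|<\theta_0$.

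### Continuation to negative $\varepsilon$

Fix $0<\beta\ll\alpha$, put $\kappa=\beta/8$, and shrink $\theta_0$ below $\beta/4$. Define a coordinate $u$ and a domain $D\subset\Omega^u\cup\Omega^s$ by
$$\tau=e^{-i\beta}\sinh u,\qquad D=\{|\operatorname{Im}u|<\kappa\}.$$
Then $|du/dz|\asymp1/r$. The two ends of $D$ lie in the sectors of (A) at $a$ and $b$. Let $\Pi$ be the half-strip of values of $\log\varepsilon$ given by
$$|\varepsilon|>R_0,\qquad -\theta_0<\theta<\pi+\theta_0 .$$

Near either end of the wider strip $|\operatorname{Im}u|\le2\kappa$, we have $\omega=(j/s)(\beta\pm\operatorname{Im}u)+o(1)$, where $j$ and $s$ belong to that endpoint. Since $3/2<j/s\le6$, this gives $\beta\le\omega\le8\beta$. So $\arg X=\omega-\theta$ stays away from $\pm\pi$ there. On the remaining compact part, $|X|$ is large. Lemma 3 thus applies uniformly on $D\times\Pi$, with $h=O(|\varepsilon|^{-1/3})$.

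By (7), (8) and $|\arg\cosh u|\le|\operatorname{Im}u|$, we have for large $R_0$
$$\arg\Big(v\frac{du}{dz}\Big)=\arg(v\tau')+\beta-\arg\cosh u\in[\beta/2,\pi/2]. \tag{14}$$
Fix $\eta\ll\beta$, and then enlarge $R_0$. Every step with $|y|\le\eta$ raises $\operatorname{Im}u$ by an amount comparable to $h$.

**Proposition 7.** *The map $\varphi$ continues holomorphically to $D\times\Pi$. It is an invariant graph, agrees with $\varphi^u$ near $a$, and satisfies $y=O(h)$.*

*Proof.* Call an open disc $B\subset\Pi$ *good* if there is a holomorphic map $\varphi$ on $D\times B$ that has $|y|\le\eta$ and agrees with $\varphi^u$ and $\varphi^s$ near the ends. Good discs exist by (B). We show that a good disc with closure in $\Pi$ lies in a larger concentric good disc.

*Step 1: improving the bound.* For $-\kappa<\operatorname{Im}u<\kappa/2$, the triple $(z,\varphi(z),\varphi^2(z))$ solves (3). For $-\kappa/2<\operatorname{Im}u<\kappa$, Lemma 3(2) gives a preimage $\psi(z)\in D$, and $(\psi(z),z,\varphi(z))$ solves (3). For $|\operatorname{Im}u|<3\kappa/4$, identity (5) holds. In each case the reason is that a holomorphic identity on a connected strip holds near $a$.

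Lemma 3(3) gives $y=O(h)$ for $|\operatorname{Im}u|\le\kappa/2$. By (14), every other point of $D$ reaches this central strip in $O(1/h)$ forward or backward steps. Along these steps $u$ moves a bounded distance, so $|U|$ and $h$ change by bounded factors. Lemma 3(1) now gives $E=O(|U|h)$ throughout $D$. Thus $|y|\le Ch\le\eta/4$, with $C$ independent of $B$.

*Step 2: extension over compact subsets of $D$.* This is Hartogs' argument. Let $B$ have radius $\varrho$. Expand $y$ in powers of the parameter about the centre of $B$, with coefficients $y_n(z)$. Then $|y_n|\le\eta\varrho^{-n}$ on $D$. By (A), on a small disc in $D$ near $a$ we have $|y_n|\le C\varrho_1^{-n}$ for some $\varrho_1>\varrho$.

By the two-constants theorem, each compact subset of $D$ has a bound $|y_n|\le C\varrho_2^{-n}$ with $\varrho_2>\varrho$. Over that compact set, $\varphi$ therefore extends to a slightly larger parameter disc. By Step 1 and continuity, we may keep $|y|\le\eta/2$ there.

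*Step 3: recovering all of $D$.* In fixed small neighbourhoods of the two ends, (A) supplies the extension, with $|y|\le\eta$. For any other $z\in D$, use $B_-(z)$ if $\operatorname{Im}u>-\kappa/2$, and $B_+(z)$ if $\operatorname{Im}u<\kappa/2$. By (14), all these discs lie in a single compact subset of $D$, for parameters near $\overline B$.

Apply Step 2 to that compact set. Parts 1 and 2 of Lemma 3 then define a step starting at $z$, as the successor or predecessor of a step of the extended graph. It is holomorphic and has $|y|\le\eta/2+O(h)\le\eta$. By Step 1, all these definitions agree with $\varphi$ for parameters in $B$. So they agree with one another, and a larger concentric disc is good.

It follows that the largest disc in $\Pi$ about the centre of a good disc is good. The centres of good discs therefore form a nonempty, open and closed subset of $\Pi$. The resulting maps agree on overlaps because they agree near $a$. ∎

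### The grazing orbit

Take $\varepsilon=-R$, that is $\theta=\pi$, and let $R\to\infty$. Let $2j$ be the order of $a$. Choose $r_*=\mathrm{const}\cdot R^{-1/j}$ so that
$$\mathcal U(C)=R^2U(r_*C)\to C^{2j}.$$
Put $C_n=c_n/r_*$ and $h_*=1/(Rr_*)$. Since $j\ge2$, we have $h_*\to0$. Equation (4) gives
$$C_{n+1}-C_n=h_*\Big(1-\frac{w_n+w_{n+1}}2\Big),\qquad w_{n+1}^2-w_n^2=-2h_*\,\mathcal U'(C_n)+O(h_*^2). \tag{15}$$
Away from $w=0$, this is a convergent one-step scheme for
$$\dot C=1-w,\qquad \frac{d}{dt}(w^2)=-4jC^{2j-1}. \tag{16}$$
The system (16) conserves
$$H=\tfrac16-\tfrac12w^2+\tfrac13w^3-C^{2j}.$$
The level $H=0$ contains the grazing point $(C,w)=(C_*,0)$, where $C_*=6^{-1/(2j)}$.

**Convergence near the grazing point.** Let $C_0$ be near $C_*$. Let $w_0$ be zero, or small with argument near $-\pi/4$. For small $|n|h_*$, each increment of $w_n^2$ is $-h_*$ times a number close to a positive constant. Inductively, for $n\ne0$,
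$$|w_n^2|\ge c|n|h_*,\qquad \arg w_n^2\in(-5\pi/4,\pi/4).$$
Rouché's theorem solves (15) at each step, forward and backward, with the square root specified by this range of arguments. Since $w_n\ne0$ for $n\neq0$, each finite orbit segment is holomorphic in $(C_0,w_0)$ near these data, including at $w_0=0$.

By the Arzelà–Ascoli theorem, the interpolated sequences $(C_n,w_n^2)$ have subsequences converging to solutions of (16). Such a solution is unique by Gronwall's inequality, because the relevant Lipschitz constant of the square root is $O(|t|^{-1/2})$, which is integrable. So the scheme converges uniformly for these initial data too.

**The limit geometry.** The rescaled sector $\Sigma_R$ is a fixed sector $\Sigma=\{0<|C|<c_2,\ |\arg C|<\pi/(4j)\}$, where we may take $c_2<C_*$. The rescaled domain $D$ tends to the sector $D_\infty=\{|s\arg C-\beta|<\kappa\}$. By Lemma 3(3) and Proposition 7, the graphs $\varphi^u$ over $\Sigma$ and $\varphi$ over $D_\infty$ converge locally uniformly to the branch
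$$w=\mathsf w(C):=1+\Delta(e^{-i\pi}C^j)$$
of $H=0$.

On this branch, for $0<\arg C<\pi/(4j)$, formula (6) gives $\operatorname{Im}\mathsf w<0$ and
$$\arg\dot C=\gamma j\arg C+(1-\gamma)\pi\in[\,j\arg C,\ \pi/2).$$
So $|C|$ and $\arg C$ increase along solutions, and $d\arg C/d\log|C|\ge\arg C$. The real segment $(0,C_*)$ is a trajectory, on which $0<\mathsf w<1$.

Consider the following path on this branch. Start at $C_*$, follow the circle $|C|=C_*$ counterclockwise to the ray $\arg C=\beta/s$, and follow that ray inward into $\Sigma$. Near the start, $\arg\mathsf w\to-\pi/4$, so the convergence statement above applies.

From each point of the path other than $C_*$, the backward solution enters $\Sigma$ and the forward solution enters $D_\infty$, without meeting $w=0$. This follows from the monotonicity just proved: a backward solution stays in $|C|\le C_*$ and cannot cross the real trajectory.

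The same holds at $C_*$, apart from the initial instant. Its backward solution is the real trajectory. Its forward solution has $w\sim-i\sqrt{ct}$, so it enters the upper half-plane on the branch $\mathsf w$.

**The contradiction.** Near each point of the path, choose times $T_-\le0\le T_+$ at which the limit solution lies in $\Sigma$ and $D_\infty$ respectively. For the discrete orbit with initial data $(C_0,w_0)$, put $n_\pm=\lfloor T_\pm/h_*\rfloor$ and
$$G_-=R\,\big(z_{n_-+1}-\varphi^u(z_{n_-})\big),\qquad G_+=R\,\big(z_{n_++1}-\varphi(z_{n_+})\big).$$
These functions converge to $\mathsf w(C(T_\pm))-w(T_\pm)$. Each limit is $H(C_0,w_0)$ times a nonvanishing factor, since $H$ is conserved and $\partial_wH\ne0$ at the times $T_\pm$.

Along the path $\partial_CH\ne0$. By Hurwitz's theorem, for large $R$ and for $w_0$ on the path, the equation $G_\pm=0$ has a unique simple solution $C_0=C^\pm(w_0)$ near the path. It is holomorphic in $w_0$, also at $w_0=0$.

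These solutions do not depend on the choice of $T_\pm$. Indeed, the graphs are invariant, and the times that a limit solution spends in each sector form an interval. A finite cover of the path thus gives two analytic continuations, $C^+$ and $C^-$.

At the far end of the path we may take $T_\pm=0$, and there $\varphi=\varphi^u$. So $C^+=C^-$ along the whole path. In particular, $G_-=0$ and $G_+=0$ define **the same smooth curve** near a step $(z_0,z_1)$ with $w_0=0$.

At that step $\ell_{12}(z_0,z_1)=0$, while $\ell_{12}\neq0$ at both adjacent steps. Differentiating (3), with $(z_0,z_1)$ as coordinates, gives
$$\partial z_{-1}/\partial z_1=0,\qquad \partial z_2/\partial z_0=0 .$$
Now $G_-$ is a holomorphic function of $(z_{-1},z_0)$, and $G_+$ is a holomorphic function of $(z_1,z_2)$. Therefore
$$\partial G_-/\partial z_1=0,\qquad \partial G_+/\partial z_0=0 .$$
Both differentials are nonzero, because the zeros in $C_0$ are simple. So the two curves are **transverse**, a contradiction.

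Sections 6 and 7 cover all cases. This proves Theorem 3, and with it Theorem 1. ∎
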